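\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}

\begin{document}
\title[Regular foliations by curves]{Regular foliations by curves\\ on Calabi-Yau manifolds\\
and on a rationally connected terminal threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We show that there is an $n$-dimensional Calabi-Yau manifold (simply connected, with holonomy $SU(n)$) carrying a regular holomorphic foliation by curves if and only if $n$ is odd. Such a foliation is never algebraic, and can have Zariski dense leaves. We then show that Touzet's conjecture on the algebraicity of regular foliations on rationally connected manifolds becomes false when terminal singularities are allowed, even if the smooth locus itself is rationally connected. The example is a threefold with $22$ points of type $\frac12(1,1,1)$. Both constructions divide a regular foliation by involutions whose fixed loci are unions of leaves. Touzet's conjecture in its original, smooth, form is not settled here.
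\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A holomorphic foliation $\cF$ on a complex projective manifold $X$ is \emph{regular} if it is a subbundle of $T_X$, and \emph{algebraic} if its general leaves are the fibres of a rational map. Regular foliations on surfaces are classified in \cite{Br}. There are none on a K3 surface, and on a rational surface there are only the rulings of the Hirzebruch surfaces. We ask what remains of these two facts in higher dimension.

The first one leads to the question whether a Calabi-Yau manifold can carry a regular foliation. When both $K_X$ and the canonical bundle $K_\cF:=\det \cF^*$ are numerically trivial, $\cF$ is parallel for the Ricci-flat metrics and is described by the decomposition theorem of \cite{Be} (see \cite{LPT} for much more general results). This case is excluded if the holonomy is irreducible. When $K_\cF\not\equiv 0$, I know of no example and of no non-existence theorem in the literature in dimension at least $3$. We answer the question for foliations by curves (Theorem \ref{CY}): they exist in every odd dimension, and in no even one.

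The second fact is the origin of a conjecture of F. Touzet, stated in \cite{Dr}: a regular foliation on a rationally connected manifold should be algebraic. This is proved in \cite{Dr} for weak Fano manifolds. See \cite{Fi} for threefolds, and \cite{FMST} for positive characteristic. Since the minimal model program does not preserve smoothness, it is natural to allow quotient singularities, regularity being understood on the local smooth covers. One must then discard the linear foliations on the rationally connected quotients of Abelian varieties, and similar quotients of manifolds which are not rationally connected. This is done by requiring the \emph{smooth locus} to be rationally connected. We show that the resulting statement is false, already for threefolds with the simplest terminal quotient singularities (Theorem \ref{RC}). I have not been able to remove the singular points.

The ingredients are classical. In the first construction, a twisted vector field is made nowhere zero by adding translations along elliptic curves, as for the turbulent foliations of \cite{Gh} and \cite{Br}. The manifolds are of Kummer type, and in dimension $3$ they are among the fibre products of \cite{Sc}. The second construction starts from the characteristic foliation of a smooth hypersurface in a symplectic manifold. In the compact case, these give non-algebraic regular foliations on simply connected manifolds of general type (\cite{HV}). We use instead an energy level of a geodesic flow in a cotangent bundle, and show that the foliation stays regular on its compactification, which is a conic bundle.

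\section{The smooth case}

A \emph{Calabi-Yau manifold} is here a simply connected projective manifold $X$ of dimension $n\geq 2$, with $K_X$ trivial and $h^0(X,\Omega^p_X)=0$ for $0<p<n$. Its Ricci-flat K\"ahler metrics have holonomy $SU(n)$ (\cite{Be}), and so $T_X$ is stable for any polarisation.

\begin{theorem}\label{CY} Let $n\geq 2$. There exists a Calabi-Yau manifold of dimension $n$ carrying a regular foliation by curves if and only if $n$ is odd. More precisely:

(1) If a compact K\"ahler manifold $X$ with $c_1(X)=0$ carries a regular foliation by curves, all of its Chern numbers vanish.

(2) For $n=2k+1$, $k\geq 1$, there are a Calabi-Yau manifold $X$ of dimension $n$ and a fibration $\varphi:X\to \PP^k$ with the following property. For every $d\geq 2k+2$, $X$ carries a regular foliation by curves $\cF$ which has a Zariski dense leaf, and such that $K_\cF=\varphi^*\cO(d)$.
\end{theorem}

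\begin{remark} The regular foliations on the single manifold $X$ of (2) thus do not form a bounded family. Claim (1) is an immediate consequence of Bott's vanishing theorem. It says nothing about foliations of higher rank.
\end{remark}

\begin{proof}[Proof of Theorem \ref{CY}] Let $\cF\subset T_X$ be a line subbundle and $N:=T_X/\cF$. By \cite{Bo}, any homogeneous polynomial of weighted degree greater than the rank $n-1$ of $N$ in the real Chern classes of $N$ vanishes. If $c_1(X)=0$, then $c_1(\cF)=-c_1(N)$, and so:
$$c(T_X)=(1-c_1(N))\cdot c(N).$$
Each Chern number of $X$ is thus a polynomial of degree $n$ in the $c_i(N)$, which proves (1). In particular $\chi(\cO_X)=0$, whereas $\chi(\cO_X)=2$ for an even-dimensional Calabi-Yau manifold.

We now prove (2). Let $Q_0,\dots,Q_k$ be general quadratic forms in $x=(x_0,\dots,x_k)$, and let $Q:=Q_0\cdots Q_k$. The corresponding quadrics of $\PP^k$ are smooth, they cross normally, and no point lies on all of them. No component of $\{Q=0\}$ is contained in a coordinate hyperplane. Define:
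$$Y:=\{y_i^2=Q_i(x),\ i=0,\dots,k\}\subset \PP^{2k+1}.$$
Since $x\neq 0$ on $Y$, we have a finite map $\pi:Y\to \PP^k$, which is the fibre product of the double covers branched along the $Q_i$. Thus $Y$ is a smooth complete intersection of dimension $k$. It is connected, and $K_Y$ is trivial.

Let $E_i=\C/\Lambda_i$, $i=0,\dots,k$, be pairwise non-isogenous elliptic curves, with linear coordinates $z_i$. We put $A:=E_0\times\dots\times E_k$ and $Z:=Y\times A$. Let $g_i$ be the involution of $Z$ which changes the signs of $y_i$ and $z_i$, and of no other coordinate. The $g_i$ generate a group $G\cong(\Z/2)^{k+1}$, and $Y/G=\PP^k$.

The fixed locus of $g_i$ is $Z_i:=\{y_i=0,\ 2z_i\in\Lambda_i\}$, which is smooth of codimension $2$. The stabiliser of a point $p\in Z$ is generated by the $g_i$ with $i\in I:=\{i\,|\,p\in Z_i\}$. If $x_a(p)\neq 0$, the functions $y_i/x_a$, $i\in I$, are part of a system of local coordinates on $Y$, the other ones being invariant under this stabiliser. So, near $p$:
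\begin{equation}\label{local}
Z\cong (\C^2)^I\times \C^{n-2|I|},
\end{equation}
where $g_i$ acts by $-1$ on the $i$-th plane, and trivially on the other factors. Let $\widetilde Z$ be the blow-up of the product of the ideals of the $Z_i$. In the chart \eqref{local}, it is obtained by blowing up the origin of each plane. We set:
$$X:=\widetilde Z/G,$$
and denote by $\varphi:X\to \PP^k$ the map induced by $\pi$.

\begin{lemma}\label{isCY} $X$ is a Calabi-Yau manifold of dimension $2k+1$.
\end{lemma}

\begin{proof} By \eqref{local}, $X$ is smooth, and $X\to Z/G$ is locally a product of minimal resolutions of $A_1$-singularities and of a smooth factor. It is thus crepant.

By the Lefschetz theorem, the holomorphic forms on $Y$ are spanned by $1$ and by the residue volume form $\Omega_Y$, and $g_i^*\Omega_Y=-\Omega_Y$ for each $i$. The $G$-invariant holomorphic forms on $Z$ are therefore spanned by $1$ and $\Omega_Y\wedge dz_0\wedge\dots\wedge dz_k$. The latter trivialises $K_X$. Any holomorphic form on $X$ lifts to an invariant form on $\widetilde Z$, and so comes from $Z$. Hence $h^0(X,\Omega^p_X)=0$ for $0<p<n$.

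The fibres of $X\to Z/G$ are products of projective lines, and have simply connected tubular neighbourhoods, so that $\pi_1(X)=\pi_1(Z/G)$. Let $Y'$ be the universal cover of $Y$, and let $G'$ be the group of all lifts to $Y'$ of the elements of $G$. Then $Z/G$ is the quotient of $Y'\times\C^{k+1}$ by $(\oplus_i\Lambda_i)\rtimes G'$. By \cite{Ar}, $\pi_1(Z/G)$ is the quotient of this group by the subgroup $R$ generated by the elements which have a fixed point.

Since $Y'/G'=\PP^k$ is simply connected, the same theorem shows that $G'$ is generated by elements fixing some $y\in Y'$. These fix $(y,0)$, and so $G'\subset R$. Next, let $g_i'\in G'$ be a lift of $g_i$ which fixes a point $y$, and let $\lambda\in\Lambda_i$. Then $(\lambda,g'_i)$ fixes $(y,\lambda/2)$, and so $\lambda\in R$. Thus $\pi_1(X)=\{1\}$.
\end{proof}

The next lemma, which is used again in \S\ref{sing}, allows us to descend foliations from $Z$ to $X$.

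\begin{lemma}\label{descent} Let $H$ be a finite group acting on a germ of manifold $(Z,p)$, and let $\xi$ be an $H$-invariant vector field with $\xi(p)\neq 0$. There is an $H$-equivariant isomorphism $(Z,p)\cong (\C,0)\times (T,p)$, where $H$ acts trivially on the first factor, which takes $\xi$ to the coordinate vector field of this factor.

In particular, let $\widetilde Z$ be the blow-up of an $H$-invariant product of ideals of fixed loci of elements of $H$, and assume that $\widetilde Z/H$ is smooth. Then $\xi$ induces a nowhere vanishing vector field on $\widetilde Z/H$.
\end{lemma}

\begin{proof} Linearise the action, and take for $T$ an invariant hyperplane complementary to $\C\cdot\xi(p)$. The flow of $\xi$ commutes with $H$, and gives the isomorphism. The fixed locus of any $h\in H$ is then $(\C,0)\times T^h$. Hence $\widetilde Z/H=(\C,0)\times(\widetilde T/H)$, where $\widetilde T$ is the corresponding blow-up of $T$.
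\end{proof}

Write $d=2k+2+e$. Let $v_0:=\sum_a\lambda_ax_a\,\partial/\partial x_a$ be a diagonal vector field on $\PP^k$, with $\lambda_0,\dots,\lambda_k$ linearly independent over $\Q$. Its orbits in the torus $\{x_0\cdots x_k\neq0\}$ are Zariski dense. The section $x_0^eQ\,v_0$ of $T_{\PP^k}(d)$ vanishes on the branch locus of $\pi$, and so lifts to a $G$-invariant section $v$ of $T_Y\otimes\pi^*\cO(d)$. Let $s_0,\dots,s_k$ be general forms of degree $d-1$ in $x$. We put:
\begin{equation}\label{xi}
\xi:=v+\sum_{i=0}^k s_i(x)\,y_i\,\frac{\partial}{\partial z_i}\ \in H^0(Z,T_Z\otimes \pi^*\cO(d)).
\end{equation}
This section is invariant under $G$, and under the translations of $A$.

It vanishes nowhere. Indeed, at a zero of $\xi$ all the products $s_iQ_i$ would vanish. But for any $I\subset\{0,\dots,k\}$, the set $\{Q_i=0,\ i\in I\}$ has dimension $k-|I|$ (it is empty if $|I|=k+1$), and the $k+1-|I|$ general forms $s_i$, $i\notin I$, have no common zero on it.

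Using local trivialisations of $\cO(d)$ on $\PP^k$, we can apply Lemma \ref{descent} at each point of $Z$. Thus $\xi$ induces a nowhere vanishing section of $T_X\otimes\varphi^*\cO(d)$, that is, a regular foliation by curves $\cF$ with $K_\cF=\varphi^*\cO(d)$. It remains to produce a Zariski dense leaf, and it is sufficient to do this on $Z$. This is the object of the next lemma.
\end{proof}

\begin{lemma}\label{dense} After multiplying the $s_i$ by suitable non-zero constants, the foliation defined by \eqref{xi} has a leaf which is Zariski dense in $Z$.
\end{lemma}

\begin{proof} No component of $\{Q=0\}$ is invariant under $v_0$, since each of them meets the torus. Let $\Sigma\subset\{Q=0\}$ be the set of points at which this divisor is singular, or is tangent to $v_0$, or at which one of the $s_i$ vanishes. It has codimension at least $2$ in $\PP^k$, and so the union of the orbits of $v_0$ which meet $\Sigma$ has measure zero. We fix an orbit $x(t)=(b_ae^{\lambda_at})_a$, $t\in\C$, which lies in the torus and avoids $\Sigma$. For each $j$, the function $Q_j(x(t))$ is an exponential sum with at least two distinct exponents. By Hadamard's factorisation theorem it has zeros, and these are simple by the choice of $\Sigma$.

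Let $D$ be a connected component of the Riemann surface $\C\times_{\PP^k}Y$. It is finite and surjective over $\C$. Let $D^*\subset D$ be the complement of the zeros of $Q$. Over $D^*$, the leaves of $\xi$ are obtained by integrating the equations:
$$dz_i=\eta_i:=\frac{s_i\,y_i}{x_0^e\,Q}\,dt,\qquad i=0,\dots,k.$$
Let $L$ be one of these leaves, and let $M$ be its Zariski closure. Since the orbit $x(t)$ is Zariski dense in $\PP^k$, $M$ projects onto $Y$.

For $j=0,1$, choose a point $p_j\in D$ lying over a zero $t_j$ of $Q_j(x(t))$. Then $w:=y_j/x_0$ is a local coordinate at $p_j$, and both $Q$ and $t-t_j$ vanish to order $2$ in $w$. Hence $\eta_j$ is holomorphic at $p_j$, while for $i\neq j$, $\eta_i$ has a simple pole there, with residue $r_{ij}\neq0$. Multiplying $s_i$ by a constant multiplies $r_{ij}$ by the same constant, and does not change $\Sigma$. We may thus assume that $2\pi\sqrt{-1}\,r_{ij}$ has infinite order in $E_i$ whenever $i\neq j$.

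Let $\tau_j\in A$ be the point with coordinates $2\pi\sqrt{-1}\,r_{ij}$ for $i\neq j$, and $0$ for $i=j$. Following $L$ over a small loop around $p_j$ leads from a point $(y,z)$ to $(y,z+\tau_j)$. Since translations permute the leaves, $L+\tau_j=L$. The stabiliser $B\subset A$ of $M$ is thus an algebraic subgroup which contains $\tau_0$ and $\tau_1$, and so its identity component projects onto each $E_i$. Because the $E_i$ are pairwise non-isogenous, the Abelian subvarieties of $A$ are the partial products. Hence $B=A$, and $M=Z$.
\end{proof}

The non-algebraicity of these foliations is not an accident of the construction. To see this, we use the following standard fact.

\begin{lemma}\label{finite} Let $\cF$ be a regular and algebraic foliation by curves on a projective manifold $X$. The holonomy group of any leaf is finite.
\end{lemma}

\begin{proof} Let $f:X\dashrightarrow\PP^{n-1}$ be a dominant rational map which is constant on the leaves. Let $p\in X$, and let $T$ be an irreducible hypersurface, smooth at $p$ and transversal to $\cF$ there. Near $p$, $f$ is the composite of the projection onto $T$ along the leaves with a meromorphic map on $T$. Thus $f_{|T}$ is defined and generically finite, say of degree $\delta$. It is preserved by the holonomy germs of $(T,p)$. Any $\delta+1$ distinct such germs would send a general point close to $p$ to $\delta+1$ distinct points of a general fibre of $f_{|T}$, which is impossible.
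\end{proof}

\begin{proposition}\label{never} A regular foliation by curves $\cF$ on a Calabi-Yau manifold $X$ is not algebraic.
\end{proposition}

\begin{proof} Assume that it is. The closure of a general leaf is an invariant curve, and so is a compact leaf, since $\cF$ is regular. Its holonomy is finite by Lemma \ref{finite}. By the global stability theorem of \cite{Pe}, valid on any compact K\"ahler manifold, all the leaves are then compact with finite holonomy. The normal bundle $N$ is flat along each leaf, and $K_\cF=\det N$. The leaves thus have genus one.

By Reeb stability, each leaf has a neighbourhood $U/H$, where $H$ is its holonomy group, acting freely, and $U$ is a smooth family of genus one curves over a ball. The general fibre of $U$ maps isomorphically onto a leaf. The $j$-invariants of these fibres define a holomorphic function on $X$, which is constant. The families $U$ are thus locally trivial, with a fixed fibre $E=\C/\Lambda$. Since $dz^{\otimes 12}$ is invariant under all the automorphisms of $E$, it defines a nowhere vanishing section of $K_\cF^{\otimes12}$. Then $\cF\subset T_X$ has degree zero, and this contradicts the stability of $T_X$.
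\end{proof}

\section{The singular version}\label{sing}

Let $X$ be a normal projective variety with isolated quotient singularities. A foliation on $X$ is said to be \emph{regular} if it is so on $X_{\rm reg}$, and if its lift to the smooth local cover of each singular point is regular. We say that $X_{\rm reg}$ is \emph{rationally connected} if two general points lie on the image of a morphism $\PP^1\to X_{\rm reg}$. Rational curves lift to \'etale covers, and so no quasi-\'etale cover of such an $X$ is a torus, or even maps dominantly to a non-uniruled variety of positive dimension.

\begin{theorem}\label{RC} There exist a projective threefold $X$ and a foliation by curves $\cF$ on $X$ such that:

(1) $X$ has $22$ singular points, each of them isomorphic to $\C^3/\pm1$;

(2) $X_{\rm reg}$ is rationally connected;

(3) $\cF$ is regular, and is not algebraic.
\end{theorem}

We first construct a regular foliation on a smooth conic bundle over the square of a curve. We then divide by a finite group, chosen in such a way that the base becomes a del Pezzo surface.

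\subsection{A geodesic flow}\label{flow} Let $C$ be a smooth projective curve of genus at least $2$, and let $S:=C\times C$. We have $\Omega^1_S=K_1\oplus K_2$, where $K_i$ is the pull-back of $K_C$ by the $i$-th projection. Let $c$ be a non-zero section of $K_1\otimes K_2$ whose divisor of zeros $\Delta$ is smooth. In the bundle of lines of $K_1\oplus K_2\oplus\cO_S$, we consider the conic bundle:
$$W:=\{[\xi_1:\xi_2:\xi_0]\ |\ \xi_1\xi_2=c\,\xi_0^2\}\longrightarrow S.$$
Its affine part $W^0:=\{\xi_0=1\}$ is a hypersurface of the cotangent bundle $T^*S$. The complement of $W^0$ consists of the two disjoint sections $S_1:=[1:0:0]$ and $S_2:=[0:1:0]$.

\begin{proposition}\label{geod} The threefold $W$ is smooth. The kernel of the restriction to $W^0$ of the symplectic form of $T^*S$ extends to a regular foliation by curves $\cG$ on $W$, and $\cG$ is not algebraic.
\end{proposition}

\begin{proof} Let $z_1,z_2$ be local coordinates on the two factors of $S$. We write covectors as $\xi_1dz_1+\xi_2dz_2$, and $c=c(z_1,z_2)\,dz_1\otimes dz_2$. Let $c_i:=\partial c/\partial z_i$. Then $W^0$ is the zero set of $h:=\xi_1\xi_2-c(z_1,z_2)$, whose Hamiltonian vector field is:
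\begin{equation}\label{ham}
\theta=\xi_2\frac{\partial}{\partial z_1}+\xi_1\frac{\partial}{\partial z_2}
+c_1\frac{\partial}{\partial \xi_1}+c_2\frac{\partial}{\partial \xi_2}.
\end{equation}
At a zero of $\theta$ on $W^0$ we would have $\xi_1=\xi_2=0$ and $c=c_1=c_2=0$, which is excluded because $\Delta$ is smooth. Thus $W^0$ is smooth, and $\theta$ spans the kernel of the symplectic form at each of its points.

Near $S_1$, we have on $W$ the coordinates $z_1,z_2$ and $u:=\xi_0/\xi_1$, since the equation of $W$ is $\xi_2/\xi_1=cu^2$ there. Hence $W$ is smooth along $S_1=\{u=0\}$. On $W^0$ we have $\xi_1=1/u$ and $\xi_2=cu$, so that:
\begin{equation}\label{infty}
u\,\theta=\frac{\partial}{\partial z_2}+c\,u^2\frac{\partial}{\partial z_1}-c_1u^3\frac{\partial}{\partial u}.
\end{equation}
This vector field is holomorphic and nowhere zero. The same holds near $S_2$, by symmetry. So $\cG$ is regular.

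By \eqref{infty}, the curves $\{a\}\times C\subset S_1$ are compact leaves. Fix a general $a$, and a coordinate $z_1$ centred at $a$. We see $c(z_1,\cdot)\,dz_2$ as a holomorphic $1$-form $\omega_{z_1}$ on $C$, depending on $z_1$. Near $\{a\}\times C$, $\cG$ is given by:
$$dz_1=u^2\,\omega_{z_1},\qquad du=-u^3\,\frac{\partial\omega_{z_1}}{\partial z_1}.$$
The holonomy along a loop $\gamma$ of $C$ is therefore of the form:
$$(z_1,u)\longmapsto\Big(z_1+u^2\int_\gamma\omega_{z_1}+O(u^4),\ u+O(u^3)\Big).$$
The form $\omega_0$ is not zero, and so has a non-zero period. For the corresponding $\gamma$, this germ is tangent to the identity, without being the identity. It thus has infinite order. By Lemma \ref{finite}, $\cG$ is not algebraic.
\end{proof}

\subsection{The quotient}\label{quotient} We now take for $C$ the curve of genus $2$ with equation $y^2=P(x^2)$, where $P$ is a cubic polynomial with simple and non-zero roots. The involutions $\iota(x,y):=(x,-y)$ and $\beta(x,y):=(-x,y)$ generate a group $V\cong(\Z/2)^2$, and $C/V=\PP^1$. The fixed points of $\iota$ are the six Weierstrass points, those of $\beta$ are the two points over $x=0$, and those of $\iota\beta$ are the two points over $x=\infty$.

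Let $\kappa\in\C^*$ be distinct from all the products $ww'$, where $w,w'$ are (possibly equal) roots of $P(x^2)$. We put:
$$c:=(x_1x_2-\kappa)\,\frac{dx_1}{y_1}\otimes\frac{dx_2}{y_2}.$$
Its divisor $\Delta$ is the inverse image of the graph of $x\mapsto\kappa/x$ under the map $(x_1,x_2):S\to\PP^1\times\PP^1$. At any point of $\Delta$, at most one of the two hyperelliptic projections is ramified, and so $\Delta$ is smooth. We can thus apply Proposition \ref{geod}.

Let $V$ act diagonally on $S$, let $\sigma$ be the exchange of the two factors, and let $\Gamma:=V\times\langle\sigma\rangle$, of order $8$. The forms $dx/y$ and $x\,dx/y$ are eigenvectors of $V$, with eigenvalues $\pm1$. Hence $c$, seen as a symmetric differential, is $\Gamma$-invariant. The natural action of $\Gamma$ on $T^*S$ is symplectic, and so induces an action on $W$ which preserves $\cG$. The non-trivial elements of $\Gamma$ are of two kinds.

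\begin{enumerate}
\item[\rm (i)] \emph{An element $g\neq1$ of $V$ has only isolated fixed points on $W$, and they lie on $S_1\cup S_2$.} Indeed, its fixed points on $S$ are the pairs of fixed points of $g$ on $C$. None of them is on $\Delta$, by the choice of $\kappa$. On the conic lying over such a pair, $g$ acts by $[\xi_1:\xi_2:\xi_0]\mapsto[-\xi_1:-\xi_2:\xi_0]$. Since $[0:0:1]$ is not on this conic, the fixed points are its two points at infinity. In suitable coordinates $(z_1,z_2,u)$, $g$ acts there by $-1$. \smallskip

\item[\rm (ii)] \emph{The fixed locus $W^s$ of any of the four involutions $s\in\sigma V$ is a smooth curve contained in $W^0$. Near each of its points, $\cG$ is generated by an $s$-invariant vector field.} Indeed, $s$ exchanges $S_1$ and $S_2$, so that $W^s\subset W^0$. If $s=\sigma g$, its fixed locus on $S$ is the graph of $g$. Near a point $(a,g(a))$, choose any coordinate $z_1$ at $a$, and the coordinate $z_2:=z_1\circ g$ at $g(a)$. Then $s$ exchanges $(z_1,\xi_1)$ and $(z_2,\xi_2)$, and the function $c(z_1,z_2)$ is symmetric. Thus the vector field \eqref{ham} is $s$-invariant. Finally $W^s=\{z_1=z_2,\ \xi_1=\xi_2,\ \xi_1^2=c(z_1,z_1)\}$ has pure dimension one, and it is smooth, as is any fixed locus of an involution on a manifold.
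\end{enumerate}

The four curves $W^s$ are pairwise disjoint, since a common point of two of them would be a point of $W^0$ fixed by a non-trivial element of $V$. Two distinct non-trivial elements of $V$ have no common fixed point either. All the non-trivial stabilisers thus have order $2$.

Let $\widetilde W$ be the blow-up of $W$ along these four curves. We define:
$$X:=\widetilde W/\Gamma,$$
and let $\cF$ be the foliation induced by $\cG$. On $\widetilde W$, each $s\in\sigma V$ acts as a reflection along the exceptional divisor lying over $W^s$. So $X$ is smooth along the images of these divisors, and $\cF$ is regular there by (ii) and Lemma \ref{descent}. The points in (i) are $2\cdot(36+4+4)=88$ in number, and their orbits have $4$ elements. They give $22$ points of type $\C^3/\pm1$, at which $(W,\cG)$ is itself the local smooth cover of $(X,\cF)$. Elsewhere $W\dashrightarrow X$ is \'etale. Thus $\cF$ is regular. It is not algebraic, since $\cG$ is not. This proves the claims (1) and (3) of Theorem \ref{RC}.

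\subsection{Rational curves in the smooth locus} Let $q:S\to B:=S/\Gamma$ be the quotient map, and let $f:X\to B$ be the induced morphism. Over a dense Zariski open subset of $B$, $f$ is a smooth conic bundle.

\begin{lemma}\label{dP} The surface $B$ has quotient singularities, and $-K_B$ is ample.
\end{lemma}

\begin{proof} The ramification divisor $R$ of $q$ is the sum of the graphs of the four elements of $V$. It is thus the inverse image of the diagonal under $S\to (C/V)\times(C/V)=\PP^1\times\PP^1$. If $F_1,F_2$ are fibres of the two projections of $S$, we get $R\equiv4(F_1+F_2)$, while $K_S\equiv2(F_1+F_2)$. Hence $q^*K_B=K_S-R\equiv-2(F_1+F_2)$.
\end{proof}

The smooth locus of a projective surface with quotient singularities and ample anticanonical class is rationally connected (\cite{KM}, see also \cite{Xu}). So $B_{\rm reg}$ contains complete very free rational curves. Their general deformations avoid any given finite set (\cite{Ko}, II.3.7), and in particular the set $f({\rm Sing}\,X)$.

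Let now $p,p'$ be general points of $X$. There is then a morphism $\nu:\PP^1\to B$ whose image contains $f(p)$ and $f(p')$, and avoids $f({\rm Sing}\,X)$. Let $U\subset\PP^1$ be an affine open subset containing preimages of these two points, over which the pull-back of $X$ is a smooth conic bundle. By Tsen's theorem, and because vector bundles on $U$ are trivial, this pull-back is isomorphic to $U\times\PP^1$. It thus has a section through $p$ and $p'$. This section extends to a morphism $\PP^1\to X$ which lifts $\nu$, and so avoids ${\rm Sing}\,X$. This proves claim (2), and ends the proof of Theorem \ref{RC}. \qed

\subsection{What is missing in the smooth case} The singular points of $X$ come only from the elements of type (i). Those of type (ii) are harmless for the foliation, although they are the ones which make $K_B$ negative. The arguments of \S\ref{flow} and \S\ref{quotient} apply to any $C$, to any $c$ with smooth divisor, and to any finite group $\Gamma\subset{\rm Aut}(C\times C)$ which preserves $c$ and whose factor-preserving subgroup acts freely. Indeed, an element $s\neq 1$ with a fixed point is then an involution $(a,b)\mapsto(g^{-1}(b),g(a))$, with $g\in{\rm Aut}(C)$, and (ii) holds for it. One obtains in this way a \emph{smooth} threefold with a regular non-algebraic foliation, fibred in rational curves over $(C\times C)/\Gamma$.

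\begin{remark} Touzet's conjecture in dimension $3$ therefore implies that none of these surfaces $(C\times C)/\Gamma$ is rational. I do not know whether this is true.
\end{remark}

\end{document}
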